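\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{examples}{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Cylinders without conjugate points in all dimensions]{On the flatness of cylinders without conjugate points in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How fast must the ends of a nonflat complete Riemannian cylinder $T^{n-1}\times\R$ without conjugate points open? We prove that the metric is flat if the lengths of generating loops, multiplied by the logarithm of the volume, grow more slowly than a linear function by a logarithmic factor. No curvature bound is needed, and the ends are not assumed to be noncollapsed. Up to the logarithmic factor the admissible growth of the loops is optimal. In particular, the flatness theorems proved for $n=2$ by K.~Burns and G.~Knieper \cite{BK} and by V.~Bangert and P.~Emmerich \cite{BE1} hold in every dimension.
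\end{abstract}

\maketitle

\section{Introduction}

Riemannian tori without conjugate points are flat. This is due to E.~Hopf \cite{Ho} in dimension two and to D.~Burago and S.~Ivanov \cite{BI} in general. On the cylinder $S^1\times\R$ the same conclusion requires a restriction on the ends. K.~Burns and G.~Knieper \cite{BK} obtained it when the curvature is bounded below and the length $l(p)$ of a shortest noncontractible loop at $p$ is bounded. H.~Koehler \cite{Ko} admitted logarithmic growth of $l$, and V.~Bangert and P.~Emmerich reached power growth.

\begin{theorem}[{\cite[Theorem 4]{BE1}}]\label{thm:BE}
A complete metric without conjugate points on $S^1\times\R$ is flat if its Gaussian curvature is at least $-c(1+t)^\kappa$ and $l\le c(1+t)^\lambda$. Here $t$ is the distance from a fixed point, $c,\kappa,\lambda\ge0$ and $2\lambda+\frac\kappa2<1$.
\end{theorem}

Later they settled the two-dimensional problem: it suffices that $\liminf l/t=0$ in both ends \cite[Theorem $2'$]{BE2}. All these cylinder theorems rest on Hopf's method and thus on the Gauss--Bonnet formula. For noncompact manifolds of higher dimension there are rigidity theorems by C.~Croke and B.~Kleiner \cite{CK} for compactly supported perturbations of flat metrics, and by C.~Guillarmou, M.~Mazzucchelli and L.~Tzou \cite{GMT} for asymptotically Euclidean metrics. In both the geometry at infinity is prescribed.

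Here we treat cylinders of any dimension $n=m+1\ge2$ under growth conditions alone. Let $T^m=\R^m/\Z^m$, let $g$ be a complete metric on $M=T^m\times\R$, and fix $p_0\in M$. Let $l(p)$ be the least number such that each of the standard generators $e_1,\dots,e_m$ of $\pi_1(M)=\Z^m$ is represented by a loop at $p$ of length at most $l(p)$. Put
\[
 \bar l(r)=\max\{l(p):d(p,p_0)\le r\},\qquad V(r)=\vol B(p_0,r).
\]
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $g$ be a complete Riemannian metric without conjugate points on $T^{n-1}\times\R$, $n\ge2$. If
\begin{equation}\label{eq:hyp}
 \bar l(r)\,\log(2+V(r))=O\big(r\,(\log r)^{-1000n-4}\big)\qquad(r\to\infty),
\end{equation}
then $g$ is flat.
\end{theorem}

For instance, if $\bar l(r)=O(r^\lambda)$ with $\lambda<1$, the volume may grow like $\exp(r^\nu)$ for any $\nu<1-\lambda$. If the volume grows polynomially, of any degree, then $\bar l$ may be linear up to a power of the logarithm. We assume no lower bound on the lengths of loops, so that cusps are allowed a priori.

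We give two consequences without a hypothesis on the volume. The first is Theorem~\ref{thm:BE} in all dimensions, with the same range of exponents.

\begin{theorem}\label{thm:ricci}
Let $g$ be a complete Riemannian metric without conjugate points on $T^{n-1}\times\R$, and let $t=d(\cdot,p_0)$. Suppose that $\mathrm{Ric}\ge-c(1+t)^\kappa$ and $l\le c(1+t)^\lambda$, where $c,\kappa,\lambda\ge0$ and $2\lambda+\frac\kappa2<1$. Then $g$ is flat.
\end{theorem}

In the second the opening of the ends is measured by tori instead of loops, and nothing else is assumed. For $n=2$ its hypothesis is just a bound on $l$.

\begin{theorem}\label{thm:tori}
Let $g$ be a complete Riemannian metric without conjugate points on $M=T^{n-1}\times\R$, and let $c>0$. Suppose that every point $p$ with $t=d(p,p_0)$ sufficiently large lies in the image of a map $T^{n-1}\to M$ which is homotopic to $a\mapsto(a,0)$ and has Lipschitz constant at most $c\,t\,(\log t)^{-1000n-5}$. Then $g$ is flat.
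\end{theorem}

\begin{examples}
(1) For $s>0$ the metric $dt^2+s^2(1+t^2)|da|^2$ has nonpositive curvature and is not flat. Its volume grows polynomially, and its loops and cross sections grow linearly, with a slope that tends to zero with $s$. Thus the powers of $r$ and $t$ in Theorems~\ref{thm:main} and~\ref{thm:tori} cannot be raised.

(2) For $n=3$ let $u,v$ be linear coordinates on $\R^2$ such that the lines $u=\mathrm{const}$ have a quadratic irrational slope. The nonflat metric $dt^2+(1+t^2)du^2+dv^2$ on $T^2\times\R$ has nonpositive curvature and cross sections of diameter $O(|t|^{1/2})$. So $l$ cannot be replaced by the diameter of the cross sections.
\end{examples}

For $n=2$ our theorems are contained in \cite{BE2}. For $n\ge3$ we do not know whether $\bar l(r)=o(r)$ alone implies flatness. We have not tried to optimize the power of the logarithm.

In place of Hopf's method we use the argument of Burago and Ivanov \cite{BI}, based on the John ellipsoid of the stable norm. We apply it to thin slabs of $M$. This requires a version of D.~Burago's bounded distance theorem \cite{Bu} whose error is controlled by $l$ alone. For general periodic metrics the error depends on further data, cf.\ \cite{CeS}; here a degree argument removes this dependence. We find that most slabs are almost Euclidean on a large scale. If an end opened at all, a mountain pass argument would produce a path that is too short to cross these slabs. Once this is excluded, both ends have flat limits, and an integral identity carries flatness from there to all of $M$.

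\medskip
\noindent{\bfseries Plan of the paper.} Section~2 contains the degree argument, and Section~3 compares distances with the stable norms of slabs. In Section~4 we derive the fundamental inequality \eqref{eq:fund} and find almost Euclidean slabs. In Section~5 we show that the ends do not open, and in Section~6 we construct the flat limits. Theorem~\ref{thm:main} is proved in Section~7, Theorems~\ref{thm:ricci} and~\ref{thm:tori} in Section~8.

\section{Short loops and their convex hull}

Throughout, $g$ is complete and has no conjugate points. In Sections~2 and~3 we only assume $\bar l(r)=o(r)$. The letters $C,c$ denote positive constants depending on $(M,g)$. In the universal cover $X$ all geodesics are minimal and depend continuously on their endpoints. We write the action of $k\in\Z^m$ as $x\mapsto x+k$, and lift paths and functions to $X$ without comment.

Choose a minimal geodesic $\sigma:\R\to M$ joining the two ends, and a lift $t\mapsto x_t$ of it. We may assume $p_0=\sigma(0)$. The \emph{height} $h=\lim_{t\to\infty}(t-d(\cdot,\sigma(t)))$ is $1$-Lipschitz on $M$, and $h(\sigma(t))=t$. Only these two properties of $h$ are used, so the ends play symmetric roles. For an interval $J$ of length $|J|$, the \emph{slabs} $M_J\subseteq M$ and $X_J\subseteq X$ are the sets where $h\in J$. Put
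\[
 \rho(r)=\sup_{s\ge r}\frac rs\,(1+\bar l(s))\quad(r\ge1),\qquad \rho(t)=\rho(\max\{1,|t|\})\quad(t\in\R).
\]
On $[1,\infty)$ the function $\rho$ is nondecreasing, while $\rho(r)/r$ decreases to $0$. In particular $\rho$ is subadditive and $\rho(Ar)\le A\rho(r)$ for $A\ge1$. If $l$ is bounded, so is $\rho$.

\begin{lemma}\label{lem:f}
There is a smooth, proper, $\Z^m$-equivariant map $f:\R^m\times\R\to X$ of odd degree with $d(f(a,t),x_t+\lfloor a\rfloor)\le C\rho(t)$.
\end{lemma}

\begin{proof}
Set $f(0,t)=x_t$. If $y=f(a,t)$ is defined for $a\in[0,1]^{j-1}$, let $s\mapsto f(a+se_j,t)$, $s\in[0,1]$, be the geodesic from $y$ to $y+e_j$. Its length is at most $\rho(t)+2d(y,x_t)$. Since $\Z^m$ is abelian, the resulting map on $[0,1]^m\times\R$ extends equivariantly, and it satisfies the estimate. The induced map $T^m\times\R\to M$ is proper, is the identity on $\pi_1$, and sends different ends to different ends. So it is properly homotopic to $(a,t)\mapsto(a,\pm t)$. Finally we approximate it by a smooth map.
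\end{proof}

In particular $f$ is onto. Hence there is an equivariant Borel map $\theta:X\to\Z^m$ with $\theta(x_t)=0$ and
\begin{equation}\label{eq:theta}
 d(x,x_{h(x)}+\theta(x))\le C_0\,\rho(h(x))
\end{equation}
for some $C_0\ge1$, and $h$ is proper on $M$. Let $\Psi=(\theta,h):X\to\R^m\times\R=\R^n$. A path from $x$ to $y$ has \emph{winding} $\theta(y)-\theta(x)$ and \emph{increment} $\Psi(y)-\Psi(x)$. It \emph{covers} $J$ if it assumes every height in $J$.

We will use a theorem of W.~Stromquist and D.~Woodall \cite{SW}: given $N$ nonatomic probability measures on a compact interval and $u\in[0,1]$, some union of at most $N$ subintervals has measure $u$ for each of them. Applied to the positive and negative variations of the coordinates, it gives:
\begin{itemize}
\item[(S)] For a piecewise smooth path $\alpha:[0,1]\to\R^N$ and $u\in[0,1]$ there are at most $2N$ nonoverlapping subpaths whose displacements add up to $u(\alpha(1)-\alpha(0))$.
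\end{itemize}

\begin{proposition}\label{prp:hull}
Let $s\ge\rho(t)$. If $a$ lies in the convex hull of $\{k\in\Z^m:d(x_t,x_t+k)\le s\}$, then $d(x_t,x_t+\lfloor a\rfloor)\le Cs$.
\end{proposition}

\begin{proof}
Write $[a]=d(x_t,x_t+\lfloor a\rfloor)$, so that $[a\pm a']\le[a]+[a']+Cs$. If $f(a,t')\in B(x_t,As)$, then $|t'-t|\le As+C\rho(t)+C\rho(t'-t)$. Since $\rho$ is sublinear, this gives $|t'-t|\le C_As$ and then
\begin{equation}\label{eq:pre}
 [a]\le C_As .
\end{equation}
Let $y\in B(x_t,1)$ be a regular value of $f$. Let $Q$ be the convex hull of the $k\in\Z^m$ with $[k]\le C's$. By \eqref{eq:pre} we can fix $C'\ge1$ such that the symmetric polytope $Q$ contains the $\R^m$-components of all points of $f^{-1}(y)$.

Let $k$ be a vertex of $Q$. Join $y$ to $y+3k$ by an arc in $B(x_t,Cs)$ transverse to $f$. Its preimage is a compact $1$-manifold. The boundary of this manifold consists of $f^{-1}(y)$ and of its translate by $3k$, and both sets have odd cardinality. So some component joins the two sets. Its projection to $\R^m$ has displacement $k^*=3k+z'-z$ with $z,z'\in Q$, and $[\,\cdot\,]\le Cs$ on it by \eqref{eq:pre}. Now (S) shows $[uk^*]\le Cs$ for all $u\in[0,1]$.

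If a linear form $L$ attains its maximum on $Q$ at the vertex $k$, then $L(k^*)\ge L(k)$. Hence $Q$ lies in the convex hull of the vectors $k^*$. By Carath\'eodory's theorem each $a\in Q$ is a sum of $m+1$ vectors $uk^*$, and so $[a]\le Cs$.
\end{proof}

Our mountain pass arguments will rest on the following observation.

\begin{lemma}\label{lem:pass}
Any two piecewise smooth paths in $X$ with the same endpoints are homotopic, with fixed endpoints, through paths not longer than the longer of the two. In particular, every number between their minimal heights is the minimal height of such a path.
\end{lemma}

\begin{proof}
Deform each path into the geodesic by replacing longer and longer initial parts by geodesics.
\end{proof}

\section{Stable norms of slabs}

In this section $J=[a,b]\subseteq[-r,r]$, $r\ge1$, and $\rho=\rho(r)$. Slabs need not be connected, so we allow short jumps. A \emph{$J$-chain} is a finite sequence of points $y_i\in X_J$ with
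\[
 d(y_{i-1},y_i)\le C_0\max\{\rho(h(y_{i-1})),\rho(h(y_i))\}.
\]
Its length is the sum of these distances. Let $d_J(x,y)$ be the infimum of the lengths of $J$-chains from $x$ to $y$. It is finite by \eqref{eq:theta}. We have $d_J\ge d$, with equality for nearby points and for the endpoints of a geodesic in $X_J$. The \emph{stable norm}
\[
 \|k\|_J=\lim_{j\to\infty}\tfrac1j\,d_J(x,x+jk)\le d_J(x,x+k)
\]
extends to a norm on $\R^m$; it is positive because a smooth equivariant map $X\to\R^m$ is Lipschitz on every slab. It decreases when $J$ increases. Moreover $\|e_i\|_J\le\rho$, and
\begin{equation}\label{eq:low}
 \|\theta(y)-\theta(x)\|_J\le d_J(x,y)+|h(x)-h(y)|+C\rho .
\end{equation}
We denote the dual norm by $\|L\|_J$ and its unit ball by $D_J$.

Let $\mathcal B_J$ be the set of functions $B$ on $X_J$ that are $1$-Lipschitz for $d_J$ and satisfy $B(x+k)=B(x)+L(k)$ for a linear form $L$, the \emph{period} of $B$. Every period lies in $D_J$. Conversely, for $L\in D_J$ the function $\inf_k\big(d_J(x_a,\cdot+k)-L(k)\big)$ has period $L$, and it maximizes $B(x_b)-B(x_a)$ among such functions. For $(w,t)\in\R^m\times\R$ put
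\[
 \xi_B(w,t)=L(w)+t\,\frac{B(x_b)-B(x_a)}{b-a},\qquad F_J=\max_{B\in\mathcal B_J}\xi_B .
\]
Then $F_J$ is a norm on $\R^n$ whose dual unit ball consists of the $\xi_B$. By convex duality, $F_J(\cdot,|J|)$ is the convex envelope of $k\mapsto d_J(x_a,x_b+k)$. Since $\pm h\in\mathcal B_J$,
\begin{equation}\label{eq:F}
 F_J(w,0)=\|w\|_J,\qquad F_J(w,t)\ge|t|=F_J(0,t).
\end{equation}
By \eqref{eq:theta}, if $h(x),h(y)\in\{a,b\}$, then
\begin{equation}\label{eq:B}
 B(y)-B(x)=\xi_B(\Psi(y)-\Psi(x))+O(\rho).
\end{equation}

The next proof follows Burago's idea \cite{Bu} of cutting and reassembling a long path.

\begin{lemma}\label{lem:bdt}
For $x,y\in X_J$ we have $d(x,y)\le\|\theta(y)-\theta(x)\|_J+C(|J|+\rho)$.
\end{lemma}

\begin{proof}
Let $k=\theta(y)-\theta(x)$ and $s=|J|+\rho$. Choose $j$ and a $J$-chain $(y_i)$ of winding $jk$ and length at most $j(\|k\|_J+1)$. Consider the polygon in $\R^{m+1}$ whose $i$-th vertex consists of $\theta(y_i)$ and the length of the chain up to $y_i$, and apply (S) with $u=1/j$. This writes $k$ as a sum of boundedly many terms. Some are windings of subchains of total length at most $\|k\|_J+1$, and the others are fractions of windings of single steps. A subchain of length $\ell$ and winding $k'$ gives $d(x_a,x_a+k')\le\ell+Cs$. By Proposition~\ref{prp:hull}, the integer part of each fraction moves $x_a$ by at most $Cs$. What remains of $k$ is a bounded lattice vector. Hence $d(x_a,x_a+k)\le\|k\|_J+Cs$, and \eqref{eq:theta} completes the proof.
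\end{proof}

\begin{lemma}\label{lem:real}
There is $C_1$ such that the following holds for $C_1\rho\le T\le|J|$ and $k\in\Z^m$, with $\Lambda=1+C\rho/T$.
\begin{enumerate}
\item[(a)] $\|L\|_J\le\Lambda\sup\{\|L\|_{J'}:J'\subseteq J,\ |J'|\le T\}$ for every linear form $L$.
\item[(b)] If a path $\alpha$ from $x$ to $y$ covers $J$, then $d(x,y+k)\le\len\alpha+\Lambda\|k\|_J+CT$.
\item[(c)] $d(x_a,x_b+k)\le\Lambda F_J(k,|J|)+CT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose levels $a=t_0<\dots<t_N=b$ with gaps in $[T/20,T/10]$, and let $J_i=J\cap[t_{i-1}-T/5,t_i+T/5]$. Consider a $J$-chain of length $\ell$ from $x_a$ to $x_a+k$ or to $x_b+k$. Whenever it comes within $C_0\rho$ of a level $t_i$ other than the one last met, insert a detour of length $\le C\rho$ to $x_{t_i}+\Z^m$, and cut there. A leftover at the end is attached to the last piece. The new total length is at most $\Lambda\ell$. The pieces joining the levels $t_{i-1}$ and $t_i$ alternate in direction, so their translates concatenate to one $J_i$-chain, of winding $k_i$ say. We have $\sum k_i=k$.

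If the chain ends at $x_a+k$, we get $\sum\|k_i\|_{J_i}\le\Lambda\ell$. Applied to multiples of $k$, this gives $\|L\|_J\le\Lambda\max_i\|L\|_{J_i}$ and hence (a). By duality and Carath\'eodory's theorem, $k$ is a sum of at most $m+1$ vectors $w_i$ with $\sum\|w_i\|_{J_i}\le\Lambda\|k\|_J$. Round them to lattice vectors with the same sum. Realize each of these by Lemma~\ref{lem:bdt} at a point of $\alpha$ with height in $J_i$. This proves (b).

For (c) let $Q_i=\{(k',d_{J_i}(x_{t_{i-1}},x_{t_i}+k')):k'\in\Z^m\}\subseteq\R^{m+1}$. Since $F_J(\cdot,|J|)$ is a convex envelope, the above decomposition shows that the convex hull of $\sum Q_i$ contains a point $(k,\ell)$ with $\ell\le\Lambda(F_J(k,|J|)+1)$. By the Shapley--Folkman lemma \cite{St}, $(k,\ell)=\sum(w_i,\ell_i)$, where $(w_i,\ell_i)$ lies in the convex hull of $Q_i$ for all $i$, and in $Q_i$ with at most $m+1$ exceptions. The exceptional terms satisfy $\|w_i\|_{J_i}\le\ell_i+T$. We round and realize them as before.
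\end{proof}

Let $\phi_s$ be the geodesic flow and $\mu$ the Liouville measure on $T^1M$, normalized so that it projects to the volume. Let $\Omega\subseteq M$ be a compact smooth domain. Almost every unit vector over $\Omega$ is either \emph{trapped}, i.e.\ its whole geodesic stays in $\Omega$, or tangent to a \emph{chord}, a maximal compact geodesic segment in $\Omega$. By Santal\'o's formula the chords carry a measure of total mass $c_n\mathcal H^m(\partial\Omega)$ such that integrating along chords and then over all chords gives the $\mu$-integral over the nontrapped vectors.

We use F.~John's theorem in the same form as \cite{BI}. For a norm $F$ on $\R^N$ there are finitely many linear forms $\xi_i$ of dual norm one and $\lambda_i>0$ such that
\begin{equation}\label{eq:john}
 F^2\le\sum\lambda_i\xi_i^2,\qquad\sum\lambda_i=N .
\end{equation}

\begin{proposition}\label{prp:iso}
Every function $\zeta$ of bounded variation with support in $M_{[-r,r]}$ satisfies $\int|\zeta|\le Cr\int|d\zeta|$.
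\end{proposition}

\begin{proof}
By approximation and the coarea formula it suffices to prove $\vol\Omega\le Cr\mathcal H^m(\partial\Omega)$ for smooth domains $\Omega\subseteq M_J$, $J=[-2r,2r]$. Apply \eqref{eq:john} to $\|\cdot\|_J$, choose $B_i\in\mathcal B_J$ with periods $\xi_i$, and put $\BB=(\sqrt{\lambda_i}B_i)_i$. The mean of $|d\BB(v)|^2$ over almost every unit sphere is at most $m/n<1$. On the other hand, Lemma~\ref{lem:bdt} gives $d(x,y)\le|\BB(y)-\BB(x)|+Cr$ on $X_J$. So the integral of $1-|d\BB|$ along any geodesic segment in $\Omega$ is at most $Cr$. Its integral over the trapped vectors is therefore nonpositive, and Santal\'o's formula yields $(1-\sqrt{m/n})\vol\Omega\le Cr\mathcal H^m(\partial\Omega)$.
\end{proof}

\section{The fundamental inequality}

From now until the end of Section~7 we assume \eqref{eq:hyp}. With a large scale $r$ we associate $\rho=\rho(r)$ and
\[
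 \tau=(\log r)^{-2},\quad\eps=\tau^{25},\quad\delta=\eps^{5n},\quad K=\lceil\delta^{-2}\rceil,\quad H=K\rho .
\]
Since $V$ is monotone, \eqref{eq:hyp} remains true with $\rho$ in place of $\bar l$. Hence
\begin{equation}\label{eq:omega}
 \rho\,\omega\le\delta^4r,\qquad\text{where }\omega=(\log r)^3\log(3+V(20r)).
\end{equation}
Chords will refer to a smooth domain $\Omega$ with $M_{[-8r,8r]}\subseteq\Omega\subseteq M_{[-9r,9r]}$. We call an interval \emph{$s$-thick} if $\vol M_{J}\ge s$ for all its subintervals $J$ of length one.

Let $I=[a,b]\subseteq[r,2r]$ have length $H$, and let $V_I=\vol M_I$. The \emph{collar} of $M_I$ consists of its points with height within $\rho$ of $a$ or $b$. A \emph{visit} is a maximal geodesic arc on which $a<h<b$. It is \emph{deep} if it leaves the collar, and it is a \emph{crossing} if it joins the heights $a$ and $b$. Define the \emph{mean velocity} $w(v)\in\R^n$ of a unit vector $v$ over $M_I$ as follows. If $v$ is tangent to a deep visit of finite length $\ell$ and increment $\Delta$, then $w(v)=\Delta/\ell$. If the visit is a complete geodesic $\gamma$, then $w(v)=\lim_{s\to\infty}\Psi(\gamma(s))/s$, which exists almost everywhere by Birkhoff's theorem. Otherwise $w(v)=0$.

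\begin{definition}
The interval $I$ is \emph{Euclidean} (at scale $r$) if there is a Euclidean norm on $\R^n$ of the form $|(w,t)|_I^2=|w|_I^2+t^2$ such that
\begin{enumerate}
\item[(E1)] $(1-\eps)|\cdot|_I\le F_I\le(1+\eps)|\cdot|_I$, and
\item[(E2)] $\mu\{v:|w(v)-u|_I\le s\}\ge c\,s^mV_I$ whenever $|u|_I=1$ and $\eps\le s\le1$.
\end{enumerate}
Here $c>0$ is a small constant depending only on $n$. The same definition applies in $[-2r,-r]$.
\end{definition}

\begin{proposition}\label{prp:euclid}
If $r$ is large and $[r,2r]$ is $\exp(-(\log r)^3)$-thick, then nonoverlapping Euclidean intervals cover $[r,2r]$ up to a set of length $\eps r$.
\end{proposition}

\begin{proof}
(a) \emph{Choice of the intervals.} Divide $[r,2r]$, up to a remainder, into intervals of length $\rho$, and let $V_j\in[e^{-\omega},e^\omega]$ be the volumes of their slabs. We show that, apart from a fraction $C\delta\log r$, the unions $I$ of $K$ consecutive intervals have these two properties:
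\begin{enumerate}
\item[(i)] the collar has volume at most $2\delta V_I$;
\item[(ii)] the chords that meet $M_I$ without covering $I$ have measure at most $C\delta V_I/H$.
\end{enumerate}

Proposition~\ref{prp:iso} gives $V_j\le r^2\max\{V_i,V_k\}$ for $i\le j\le k$. Thus $\bar V_j\le V_j\le r^2\bar V_j$ for $\bar V_j=\max\{\min_{i\le j}V_i,\min_{k\ge j}V_k\}$. The total variation of $\log\bar V_j$ is at most $4\omega$. Group the indices into blocks of $K$. In all but $4\omega$ blocks the $V_j$ differ by factors of at most $r^3$. If $V_j>\delta(V_j+\dots+V_{j+K-1})$, then the sum from $j$ to the end of its block drops by a factor $1-\delta$ when $V_j$ is omitted. In one of the above blocks this happens at most $C\delta^{-1}\log r$ times. The same holds in the reverse direction. With \eqref{eq:omega} this proves the claim about (i).

Let $\psi_+(t)$ and $\psi_-(t)$ be the measures of the chords covering $[t,8r]$ and $[-8r,t]$, respectively. On $[r,2r]$ these functions are monotone and at most $e^\omega$. So, with at most $8\omega K/\delta$ exceptions, both functions $\log(\psi_\pm+e^{-2\omega})$ vary by at most $\delta$ on $I$. By \eqref{eq:omega} the exceptions form a fraction $\le C\delta$. The chords covering $I$ have measure at most $V_I/H$. Hence the measure in (ii) is at most
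\[
 \psi_+(b)-\psi_+(a)+\psi_-(a)-\psi_-(b)\le2\delta\big(\psi_+(a)+\psi_-(b)+2e^{-2\omega}\big)\le C\delta V_I/H .
\]

Choosing a suitable residue class of initial indices modulo $K$, we obtain nonoverlapping intervals with (i) and (ii) that omit a length $\le\eps r$. It remains to show that each of them is Euclidean. Write $F=F_I$. All $\mu$-integrals below are over $T^1M_I$.

(b) \emph{We claim that}
\begin{equation}\label{eq:speed}
 \int F(w)\,d\mu\ge(1-C\delta)V_I .
\end{equation}
We use Lemma~\ref{lem:real} with $T=\rho/\delta\le\delta H$. Consider a geodesic segment whose endpoints have heights outside $(a,b)$. By part (c) of that lemma and \eqref{eq:F}, each of its crossings satisfies $\ell\le(1+C\delta)F(\Delta)$. Let its other deep visits have lengths $\ell_j$ and windings $k_j$, $1\le j\le q$. Delete them, translate the remaining parts, and close each gap at a cost $C\rho$. Then restore the total winding by part (b). Since the segment is minimal,
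\[
 \sum\ell_j\le(1+C\delta)\sum\|k_j\|_I+Cq\rho+E .
\]
Here $E=C\delta H$ if the segment covers $I$, for then a crossing has been retained. Otherwise we first add a detour along $\sigma$ that covers $I$, and $E=CH$. Each of these deep visits spends a time $\ge\rho$ in the collar. So the integral of
\[
 1-(1+C\delta)F(w)-C\,\mathbf 1_{\mathrm{collar}}
\]
over the part of the segment in $M_I$ is at most $E$. By (ii), its integral over the nontrapped vectors is at most $C\delta V_I$. Along almost every trapped geodesic its time average is nonpositive. Indeed, if the geodesic leaves $\{a<h<b\}$, it does so at arbitrarily late times by recurrence. If it does not, then $F(w)\ge1$ by Lemma~\ref{lem:bdt}. Now (i) gives \eqref{eq:speed}.

(c) \emph{The argument of Burago and Ivanov.} Apply \eqref{eq:john} to $F$, write $\xi_i=\xi_{B_i}$, and put $\BB=(\sqrt{\lambda_i}B_i)_i$. Embed $\R^n$ in the target of $\BB$ by $(\sqrt{\lambda_i}\xi_i)_i$. The induced Euclidean norm satisfies $|\cdot|\ge F$. The mean of $|d\BB(v)|^2$ over almost every unit sphere is at most $1$.

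By \eqref{eq:B}, along a finite deep visit we have $|w|\le C$, and the integral of $\ip{d\BB-w}{w}$ is $O(\rho)$. Along a complete visit $w$ is the time average of $d\BB$. So (i) gives $\int\ip{d\BB-w}{w}\,d\mu=O(\delta V_I)$, and therefore
\[
 \int|d\BB-w|^2\,d\mu\le\int(1-|w|^2)\,d\mu+C\delta V_I .
\]
Together with \eqref{eq:speed} this yields the fundamental inequality
\begin{equation}\label{eq:fund}
 \int\Big(|d\BB-w|^2+(|w|-1)^2+2\big(|w|-F(w)\big)\Big)\,d\mu\le C\delta V_I .
\end{equation}

Let $A_p:T_pM\to\R^n$ be $d_p\BB$ followed by the orthogonal projection. Then $\int(|A_pv|-1)^2d\mu\le C\delta V_I$. Since $A_p$ is bounded, the mean of $(|A_pv|-1)^2$ over the unit sphere is at least $c|A_p^*A_p-1|^2$. Polar decomposition thus provides linear isometries $O_p:T_pM\to\R^n$ with
\begin{equation}\label{eq:O}
 \int|w(v)-O_pv|^2\,d\mu\le C\delta V_I .
\end{equation}
By \eqref{eq:speed} and \eqref{eq:O}, the nonnegative $1$-Lipschitz function $1-F$ has mean at most $C\sqrt\delta$ on the unit sphere of $|\cdot|$. Hence it is at most $C\delta^{1/2n}$ there. By \eqref{eq:F}, the norm defined by $|(w,t)|_I^2=|(w,0)|^2+t^2$ then differs from $|\cdot|$ by a factor $1+O(\delta^{1/4n})=1+o(\eps)$. This proves (E1). Property (E2) follows from \eqref{eq:O} and Chebyshev's inequality, since $\delta=o(\eps^{m+2})$.
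\end{proof}

\begin{lemma}\label{lem:pyth}
Fix $A\ge1$. Let $\alpha$ be a path in $X_J$, $J\subseteq[-Ar,Ar]$, of length at most $Ar$ and with increment $(k,t)$. Suppose that the interval between the heights of its endpoints contains nonoverlapping Euclidean intervals of scales $\ge r/A$ and of total length $|t|-s$. Then
\[
 \len\alpha\ge\sqrt{\|k\|_J^2+t^2}-2s-C_A\eps r .
\]
\end{lemma}

\begin{proof}
Let $G(k,t)=\sqrt{\|k\|_J^2+t^2}$. For each of the intervals $I$, in order, select a subpath in $X_I$ joining its two boundary levels. By \eqref{eq:B} and (E1), such a subpath with increment $\Delta$ has length at least $(1-2\eps)G(\Delta)-C_A\rho$. By \eqref{eq:low}, a remaining subpath with increment $(k',t')$ has length at least $G(k',t')-2|t'|-C_A\rho$. The numbers $|t'|$ add up to $s$, and there are at most $C_Ar/H$ subpaths. The triangle inequality for $G$ completes the proof.
\end{proof}

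\section{The ends do not open}

For $I=[a,b]\subseteq[r,2r]$ put $I^+=[a,8r]$ and $I^-=[-8r,b]$. The following lemma takes the place of Clairaut's integral.

\begin{lemma}\label{lem:escape}
Let $r$ be large and let $I\subseteq[r,2r]$ be Euclidean. For every $L\in D_I$ there is $J\in\{I^+,I^-\}$ such that $L\in D_J+\tau^4D_I$ and $J$ is $r^{-4}V_I$-thick.
\end{lemma}

\begin{proof}
Identify forms and vectors by means of $|\cdot|_I$. Choose a unit vector $u=(u',u_n)$ with $u_n\ge\eps^{1/5}$ and $|u'-L|_I\le C\eps^{1/5}$. By (E2), the set $U=\{v:|w(v)-u|_I\le\eps\}$ has measure at least $V_I/r$. It consists of the tangent vectors of certain upward crossings, each of length at most $2\eps^{-1/5}H\le r$.

We first show that a geodesic segment in $\Omega$ contains at most $Cr$ of these crossings. Consider the arc from the start of the first to the start of the last one. For $L'\in D_{[-9r,9r]}\subseteq D_I$ define the excess of a subarc as its length minus $L'$ of its winding. By Lemma~\ref{lem:bdt} we can choose $L'$ so that the total excess is at most $Cr$. By (E1), a crossing from $U$ has excess at least $\eps^{2/5}H/3$. The arc between two consecutive ones consists of a downward crossing and two arcs with endpoints at equal heights. These two have excess $\ge-C\rho$ by \eqref{eq:low}. By (E1), every $B\in\mathcal B_I$ whose period has dual norm one satisfies $|\xi_B(0,1)|\le2\sqrt\eps$. A multiple of such a function has period $L'$, so by \eqref{eq:B} the downward crossing has excess $\ge-C\sqrt\eps H$. Thus each round trip has excess at least $1$, and the bound follows.

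By recurrence, almost no vector of $U$ is trapped. So the chords meeting $U$ have measure at least $cr^{-3}V_I$. Each of them covers $I^+$ or $I^-$. Choose $J$ so that at least half of them, by measure, cover $J$. Then $J$ is $r^{-4}V_I$-thick.

Take one such chord and one of its crossings from $U$, with length $\ell$ and increment $(k,H)$. Let $k'\in\Z^m$. Replace the crossing by a path of winding $k-k'$ according to Lemma~\ref{lem:real}(c), and restore $k'$ by Lemma~\ref{lem:real}(b) for $J$, both with $T=\rho/\delta$. Minimality gives
\[
 (1-C\delta)\ell\le F_I(k-k',H)+\|k'\|_J .
\]
By rounding, this holds for all $k'\in\R^m$. By the Hahn--Banach theorem there is a linear form $\xi\le F_I$ with $\xi|_{\R^m}\in D_J$ and $\xi(k,H)\ge(1-C\delta)\ell$. Then $|\xi|_I\le1+\eps$ and $\xi(u)\ge1-C\eps$, so that $|\xi-u|_I\le C\sqrt\eps$. Hence $L$ is within $C\eps^{1/5}=C\tau^5$ of $\xi|_{\R^m}$.
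\end{proof}

\begin{proposition}\label{prp:open}
If $r$ is large and $I\subseteq[r,2r]$ is Euclidean with $V_I\ge r^{-6}$, then $\|\cdot\|_I\le(1+\tau)\|\cdot\|_{I^-}$.
\end{proposition}

\begin{proof}
Suppose that $\|z\|_{I^-}=1$ and $\|z\|_I>1+\tau$ for some $z\in\R^m$. Put $r_i=2^ir$ and $\tau_i=(\log r_i)^{-2}$.

(a) \emph{One step outwards.} Let $I_i\subseteq[r_i,2r_i]$ be Euclidean and $\tau_i\le\beta\le\tau_0$. Suppose that $\|y\|_{I_i^-}\le1$ and $\|y\|_{I_i}\ge1+\beta/2$. Put $D=D_{I_i}$, $D^+=D_{I_i^+}$ and $Z=\{L\in D:L(y)\ge1\}$. We claim that $I_i^+$ is $r_i^{-4}V_{I_i}$-thick, and that
\begin{equation}\label{eq:step}
 \tfrac\beta7D\subseteq D^+,\qquad Z\subseteq(1+63\tau_i^4/\beta^2)D^+ .
\end{equation}
Choose $L_0\in D$ with $L_0(y)=\|y\|_{I_i}$. For $L\in Z$ and $s=4\tau_i^4/\beta$, the form $(1-s)L+sL_0$ takes at $y$ a value larger than $1+\tau_i^4\|y\|_{I_i}$. So for this form Lemma~\ref{lem:escape} must hold with $J=I_i^+$. This gives the thickness and $Z\subseteq D^++(9\tau_i^4/\beta)D$. Since $Z$ contains $(1-\frac\beta6)L_0+\frac\beta6D$, and $D$, $D^+$ are convex and symmetric, \eqref{eq:step} follows.

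(b) \emph{The opening persists.} Start with $I_0=I$, $y=z$ and $\beta=\tau_0$. By (a) and Proposition~\ref{prp:euclid} we can successively choose Euclidean intervals $I_{i+1}\subseteq[r_{i+1},2r_{i+1}]\subseteq I_i^+$. Indeed, the thickness stays above $r^{-6}\prod_{j\le i}r_j^{-4}\ge\exp(-(\log r_{i+1})^3)$. The hypotheses of (a) are preserved because $I_i^-$ increases, $D_{I_i^+}\subseteq D_{I_{i+1}}$, and
\[
 \prod_{i\ge j}(1+63\tau_i^4/\tau_j^2)\le1+\tau_j/4\qquad(j\ge0).
\]
From now on $r$ is fixed, and constants may depend on it and on $z$. By \eqref{eq:step},
\begin{equation}\label{eq:comp}
 \|\cdot\|_{I_i^+}\le\|\cdot\|_{I_i}\le C\|\cdot\|_{I_i^+} .
\end{equation}
Moreover, every $L\in D_{I_0}$ with $L(z)\ge1+\tau_0/2$ lies in $2D_{I_i^+}$ for all $i$. These $L$ form a set with interior points. So the unit balls of the norms $\|\cdot\|_{I_i^+}$ are uniformly bounded.

We can run the same induction along the sequence $(I_i)$ from any index $j$, with $\beta=\tau_j$ and any vector to which it applies. This shows
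\begin{equation}\label{eq:mono}
 \|y\|_{I_j}\le(1+\tau_j)\max\{\|y\|_{I_j^-},\|y\|_{I_i^+}\}\qquad(y\in\R^m,\ i\ge j).
\end{equation}
Since $\lim_j\|y\|_{I_j^-}\le\|y\|_{I_i^+}$ for every $i$, it follows that
\[
 \|y\|_\infty=\lim\|y\|_{I_i}=\lim\|y\|_{I_i^+}\in[0,\infty]
\]
exists. It is positive for $y\ne0$, and $\|z\|_\infty>1$. Let $W$ be the subspace on which it is finite. Note that each interval $[t,2t]$ with $t\ge2r$ lies in some $I_i^+$ with $t/4<r_i\le t/2$. Also, Euclidean intervals cover each $[r_i,2r_i]$, $i\ge1$, as in Proposition~\ref{prp:euclid}. Below, $j$ is large and $R=\min I_j$.

(c) \emph{The case $W=\R^m$.} Put $s=2R/(\|z\|_\infty-1)$ and $k=\lfloor sz\rfloor$. We describe two paths from $x_R$ to $x_R+k$ of length at most
\[
 s\|z\|_\infty+o(R)=2R+s+o(R).
\]
For the first, split $k$ into a fixed large number of almost equal parts and realize each by Lemma~\ref{lem:bdt} for $I_j$. This path stays above the height $3R/4$. The second descends along $\sigma$ to $I_0$, realizes $k$ by Lemma~\ref{lem:bdt} for $I_0^-$, and ascends again. By Lemma~\ref{lem:pass} there is a path with the same endpoints and length bound whose minimal height is $R/2$.

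This path lies in $X_J$, where $J=[R/2,CR]$. By Lemma~\ref{lem:real}(a), $\|\cdot\|_J\ge(1-o(1))\|\cdot\|_\infty$. Cut the path at a lowest point and apply Lemma~\ref{lem:pyth} to both parts. We find that its length is at least $\sqrt{s^2\|z\|_\infty^2+R^2}-o(R)$, a contradiction.

(d) \emph{The case $W\ne\R^m$.} Fix an auxiliary inner product on $\R^m$ and put
\[
 s_i=r_i\max\{\operatorname{dist}(y,W):\|y\|_{I_i}\le1\}.
\]
Then $s_i\ge cr_i/\rho(r_i)\to\infty$, and $s_{i+1}\le Cs_i$ by \eqref{eq:comp}. The unit balls of the $\|\cdot\|_{I_i}$ are uniformly bounded, and by \eqref{eq:mono} they accumulate only in $W$. Hence $s_i=o(r_i)$.

Let $j\to\infty$ through indices with $s:=s_j=\max_{i\le j}s_i$. Take a vector realizing $s_j$ and subtract its projection to $W$. Since the norms $\|\cdot\|_{I_i}$ are uniformly bounded on $W$, we obtain $y\perp W$ of auxiliary length $s/r_j$ with $\|y\|_{I_j}\le C$. Let $L$ be the inner product with the unit vector in the direction of $y$. For a small fixed $c>0$, the vector $k=\lfloor cr_jy\rfloor$ satisfies
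\[
 L(k)\ge cs/2,\qquad d(x_0,x_0+k)\le s,\qquad d(x_R,x_R+k)\le R,
\]
the last by Lemma~\ref{lem:bdt}. So the geodesic from $x_R$ to $x_R+k$ has heights $\ge R/2$, while a path of length $\le2R+s$ between these points reaches the height $0$. By Lemma~\ref{lem:pass}, some path of length $\le2R+s$ between them has minimal height $s$.

Choose $s=t_0<\dots<t_q=R$ with successive ratios in $[2,4]$. Cut the path at a lowest point, and cut both parts where they first reach the levels $t_i$. A piece joining $t_i$ and $t_{i+1}$ has length at most $t_{i+1}-t_i+3s$, so its heights lie in $J_i=[t_i/3,6t_i]$. By Lemma~\ref{lem:pyth} its winding $k'$ satisfies
\[
 \|k'\|_{J_i}\le Ct_i\big(\sqrt{s/t_i}+(\log t_i)^{-25}\big).
\]
Summing over the pieces we get
\[
 \frac c2\le C\sum_{i<q}\big(2^{-i/2}+(\log t_i)^{-25}\big)\,\frac{t_i\|L\|_{J_i}}s .
\]
By Lemma~\ref{lem:real}(a) and \eqref{eq:comp}, $t_i\|L\|_{J_i}\le C\max\{s_\nu:t_i/12\le r_\nu\le3t_i\}$. So the quotients $t_i\|L\|_{J_i}/s$ are uniformly bounded, by the choice of $j$. For fixed $i$ they tend to $0$ as $j\to\infty$, because $t_i\le4^is$ and $s_\nu=o(r_\nu)$. Hence the sum tends to $0$, a contradiction.
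\end{proof}

\begin{proposition}\label{prp:cone}
The limit $|\cdot|=\lim_{r\to\infty}\|\cdot\|_{[-r,r]}$ is a Euclidean norm on $\R^m$, and $d(x,x+k)\ge|k|$. Extend it by $|(w,t)|^2=|w|^2+t^2$. Then
\begin{equation}\label{eq:cone}
 d(x,y)=|\Psi(x)-\Psi(y)|+o(r),
\end{equation}
uniformly for $|h(x)|\le r$ and $\min\{d(x,y),|\Psi(x)-\Psi(y)|\}\le r$. Moreover $\vol M_{[-r,r]}\le Cr$ for $r\ge1$, and $l$ is bounded.
\end{proposition}

\begin{proof}
(a) \emph{The norm.} Let $r$ be large. By Proposition~\ref{prp:iso}, one of the intervals $[r,2r]$, $[-2r,-r]$ is $r^{-2}$-thick, say the first. Choose a Euclidean interval $I$ in it. We claim that
\[
 \|\cdot\|_{I^\pm}\ge(1-\tau)\|\cdot\|_{[-2r,2r]} .
\]
For $I^-$ this follows from Proposition~\ref{prp:open}. If $[-2r,-r]$ is $r^{-6}$-thick, the claim for $I^+$ follows from the same proposition for the other end. If not, Lemma~\ref{lem:escape} always holds with $J=I^+$, and $(1-\tau^4)D_I\subseteq D_{I^+}$. Now Lemma~\ref{lem:real}(a) with $T=H$ gives $\|\cdot\|_{[-8r,8r]}\ge(1-C\tau)\|\cdot\|_{[-2r,2r]}$. As $\tau$ is summable over geometric sequences of scales, $|\cdot|$ is a norm.

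For large $J$ we have $d(x,x+k)=d_J(x,x+k)\ge|k|$, so $M$ has positive injectivity radius. By Croke's inequality \cite[Proposition 14]{Cr}, a ball whose radius $s$ is at most half the injectivity radius has volume at least $c_ns^n$. So $\R$ is $c$-thick, and Propositions~\ref{prp:euclid} and~\ref{prp:open} apply at all large scales in both ends. Every Euclidean interval of scale $r$ satisfies $|\cdot|\le\|\cdot\|_I\le(1+\tau)\|\cdot\|_{[-r,r]}$. Hence $|\cdot|_I\to|\cdot|$ as $r\to\infty$, and $|\cdot|$ is Euclidean.

(b) \emph{Proof of \eqref{eq:cone}.} The lower bound follows from Lemma~\ref{lem:pyth}, since $A$ is arbitrary. For the upper bound we may move the points by $r/A$, and assume $x=x_s$, $y=x_t+k$ with $t-s\ge r/A$. Euclidean intervals of scales $\ge\sqrt r$ cover $[s,t]$ up to $o(r)$. Distribute $k$ among them in proportion to their lengths, apply Lemma~\ref{lem:real}(c) to each, and follow $\sigma$ in between.

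(c) \emph{The volume.} Let $I\subseteq[r,2r]$ be Euclidean and $U=\{v:|w(v)-(0,1)|_I\le1/100\}$. Then $\mu(U)\ge cV_I$. Consider a crossing from $U$. Its length is $\ell\in[H,2H]$, and its winding satisfies $|k|\le H/50$. Extend it by geodesic arcs of length $200r$ on both sides. Let $(k',t')$ be the increment of a subarc of length $H$ of one extension, so that $|k'|\le H+|t'|+C\rho$. Replace this subarc by a piece of $\sigma$, and transfer its winding to the crossing by Lemma~\ref{lem:real}(c). Minimality gives
\[
 2H\le\ell+H\le|t'|+\sqrt{(|k|+|k'|)^2+H^2}+o(H),
\]
which forces $|t'|>H/10$. By continuity $t'$ has a constant sign on each extension, and the height changes by at least $19r$ along each. By \eqref{eq:cone}, the $\Psi$-image of the whole arc is within $o(r)$ of a uniformly traversed straight segment. So the two signs agree. Thus every chord meeting $U$ covers $[0,1]$ and spends a time at most $CH$ in $M_I$. This gives $V_I\le CH\vol M_{[0,1]}$.

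Hence $I$ contains a unit interval whose slab has volume at most $C$. The same holds in $[-2r,-r]$, and Proposition~\ref{prp:iso} yields $\vol M_{[-r,r]}\le Cr$.

(d) \emph{The loops.} By (c) there are heights $t$, arbitrarily far out in both ends, with $\vol M_{[t-2,t+2]}\le C$. Let $Z_t$ be the component of $\sigma(t)$ in $\{|h-t|<1\}\subseteq M$. By Croke's inequality its diameter is at most $C$. A step function of $h$ defines a class in $H^1_c(Z_t)$ that takes the value $1$ on $\sigma$. By Poincar\'e duality $H_m(Z_t)\to H_m(M)$ is onto. Therefore $Z_t$ separates the ends and $\pi_1(Z_t)\to\Z^m$ is onto. Consequently $\Z^m$ is generated by elements $k$ with $|k|\le d(x_t,x_t+k)\le C$. There are only finitely many such generating sets, so $l\le C$ on $Z_t$.

For $k\ne0$ the function $d(x,x+k)$ is smooth on $M$. At a critical point the corresponding loop is a closed geodesic. As its lift is minimal, the critical point is a global minimum, cf.\ \cite{CS}. So the bound on $l$ extends to the region between $Z_{t'}$ and $Z_t$. These regions exhaust $M$ as $t'\to-\infty$ and $t\to\infty$.
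\end{proof}

\section{Flat limits in the ends}

From now on $\rho$ is bounded and $\R^n$ carries the inner product of Proposition~\ref{prp:cone}. Let $S$ be its unit sphere, with the invariant probability measure $d\xi$. We regard periods as vectors. A $1$-Lipschitz function $B$ \emph{calibrates} a geodesic $\gamma$ if $B(\gamma(s))-s$ is constant.

We use a standard construction from Aubry--Mather theory. For $\xi=(L,\xi_n)\in S$ with $\xi_n\ge0$ and $j\in\mathbb N$ put
\[
 b^j_\xi(x)=\inf_{k\in\Z^m}\big(d(x_{-j}+k,x)+\ip Lk\big),\qquad B_\xi=\limsup_{j\to\infty}\big(b_\xi^j-b_\xi^j(x_0)\big).
\]
For $\xi_n<0$ use $x_j$ instead of $x_{-j}$. Since $d(x,x+k)\ge|k|$, these functions are finite. They are $1$-Lipschitz with period $L$, and Borel in $\xi$. If $\xi_n\ne0$ the infimum is attained. Then every $x$ is the endpoint of a segment calibrated by $b_\xi^j$, which starts at the height $-j$ if $\xi_n>0$ and at $j$ if $\xi_n<0$. Averaging as in \cite{BI2}, we define the Lipschitz map
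\[
 \Phi=(\Phi',\Phi_n)=n\int_S B_\xi\,\xi\,d\xi:X\to\R^m\times\R .
\]
It satisfies $\Phi(x+k)=\Phi(x)+k$. Bessel's inequality gives $|d\Phi(v)|^2\le n\int_SdB_\xi(v)^2d\xi$. Hence
\begin{equation}\label{eq:bessel}
 \text{the mean of $|d\Phi(v)|^2$ over almost every unit sphere is at most $1$.}
\end{equation}

\begin{definition}
Let $t_i\in\R$, and let $s_i=1$ for all $i$ or $s_i\to\infty$. A \emph{flat limit} is a sequence of pointed Gromov--Hausdorff approximations $P_i:(X,d/s_i,x_{t_i})\to(\R^n,0)$, with errors tending to zero, such that $P_i(x+k)=P_i(x)+k/s_i$ and the last component of $P_i$ is $(h-t_i)/s_i$.
\end{definition}

Limits of $1$-Lipschitz functions $B_i$ will mean subsequential limits of $(B_i-B_i(x_{t_i}))/s_i$, as functions on $\R^n$.

\begin{lemma}\label{lem:linear}
Consider a flat limit, and $1$-Lipschitz functions $B_i$ with periods $L_i\to L$ and limit $b$.
\begin{enumerate}
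\item[(a)] Suppose that $|L|=1$, or that $B_i$ calibrates a segment $\gamma_i:[-\ell_i,\ell_i]\to X$ with $h(\gamma_i(0))=t_i$ and $\ell_i/s_i\to\infty$. Then $b=\ip\xi\cdot$ for some $\xi=(L,\xi_n)\in S$, and limits of translates of such segments have direction $\xi$.
\item[(b)] If $\xi^i\to\xi$, and $B_i=B_{\xi^i}$ or $B_i=b^{j_i}_{\xi^i}$ with $j_i\ge|t_i|+is_i$, then $b=\ip\xi\cdot$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $b$ is $1$-Lipschitz, and $b-\ip L\cdot$ is $\Z^m$-periodic. If $|L|=1$, the derivative of this periodic function in the direction $L$ is nonpositive, hence zero. So $\nabla b=L$. In the other case of (a), $b$ calibrates a line. It is then squeezed between the two Busemann functions of this line, which agree.

In (b) we may assume $\xi_n>0$. The function $b_{\xi^i}^{j_i}$ calibrates a segment from the height $-j_i$ to $x_{j_i}$. Center it at its first point of height $t_i$. The limit line cannot point downwards, so (a) gives the claim. As the $j_i$ are arbitrary, the claim for $B_{\xi^i}$ follows.
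\end{proof}

By \eqref{eq:cone}, $\Psi/s_i$ is a flat limit whenever $s_i\to\infty$. Hence, uniformly in $\xi$,
\begin{equation}\label{eq:Bcone}
 B_\xi=\ip\xi\Psi+o(r)\quad\text{on }X_{[-r,r]}.
\end{equation}
Let $u_1,u_2,\dots$ be the functions $h-\Phi_n$ and $B_\xi-\ip\xi\Phi$, where $\xi$ runs through a countable dense subset of $S$. They are defined on $M$. On $T^1M$ put
\[
 e(v)=(|d\Phi(v)|-1)^2+\sum_j2^{-j}du_j(v)^2+\int_\R e^{-|s|}\,|d\Phi(\phi_sv)-d\Phi(v)|^2\,ds .
\]

\begin{lemma}\label{lem:mean}
We have $\int_{|h|\le r}e\,d\mu=o(r)$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$, let $T=\eta r$, and put $\bar w(v)=(\Psi(\gamma_v(T))-\Psi(\gamma_v(0)))/T$. Over $M_{[-3r,3r]}$ we have $|\bar w|=1+o(1)$. For an orthonormal basis $(\xi^j)$ let $G=\sum_j(dB_{\xi^j})^2-1$. By \eqref{eq:Bcone},
\[
 \frac1T\int_0^T\sum_j\big(dB_{\xi^j}(\phi_sv)-\ip{\xi^j}{\bar w(v)}\big)^2ds=\frac1T\int_0^TG(\phi_sv)\,ds+o(1).
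\]
Multiply by a $\frac1r$-Lipschitz cutoff $\chi$ that is $1$ for $|h|\le2r$ and $0$ for $|h|\ge3r$, and integrate. The function $G$ is bounded and has nonpositive means on the unit spheres, $\mu$ is invariant, and the volume grows linearly. So the result is at most $C\eta r+o(r)$. The same holds with $h$ in place of $B_{(0,1)}$.

Thus, in $L^2(\chi\,d\mu\,ds/T)$, the functions $dB_\xi(\phi_sv)$, $dh(\phi_sv)$, and hence $d\Phi(\phi_sv)$, have squared distance at most $C\eta r+o(r)$ from $\ip\xi{\bar w(v)}$, $\bar w_n(v)$ and $\bar w(v)$, respectively. It follows that $e(\phi_sv)$ has integral at most $C\eta r+o(r)$. This integral dominates the one in the lemma, and $\eta$ is arbitrary.
\end{proof}

By the Hardy--Littlewood maximal inequality on $\R$ we can now choose heights $t_i=t_i^+\to\infty$, and likewise $t_i=t_i^-\to-\infty$, such that for every $R>0$
\begin{equation}\label{eq:ti}
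 \limsup_{i\to\infty}\vol M_{[t_i-R,t_i+R]}\le CR,\qquad\lim_{i\to\infty}\int_{|h-t_i|\le R}e\,d\mu=0 .
\end{equation}
Put $P_i=(\Phi'-\Phi'(x_{t_i}),h-t_i)$. On these slabs $dP_i-d\Phi\to0$ in measure. As in the derivation of \eqref{eq:O}, the distance of $dP_i$ from the linear isometries tends to zero in measure.

\begin{proposition}\label{prp:limit}
A subsequence of $(P_i)$ is a flat limit with $s_i=1$.
\end{proposition}

\begin{proof}
By \eqref{eq:ti} and $d(x,x+k)\ge|k|$, the balls $B(x_{t_i},R)\subseteq X$ have bounded volume for each $R$. With Croke's inequality this shows that a subsequence of $(X,x_{t_i})$ converges to a proper length space $Y$. We may assume that the $\Z^m$-actions, the maps $P_i$ and the functions $u_j-u_j(x_{t_i})$ converge as well. Let $P:Y\to\R^n$ be the limit of the $P_i$. By \eqref{eq:theta} the $P_i$ are uniformly proper. We must show that $P$ is an isometry.

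(a) \emph{For $y\in Y$ and $\xi\in S$ there is a $1$-Lipschitz curve $\gamma:\R\to Y$ with $\gamma(0)=y$ and $P(\gamma(s))=P(y)+s\xi$, on which all $u_j$ are constant.} Let $y_i\to y$ and $\eta>0$. The vectors $v$ over $B(y_i,\eta)$ with $|dP_i(v)-\xi|<\eta$ have measure bounded below. By \eqref{eq:ti} we can choose $v_i$ among them such that $e(v_i)\to0$ and $\int_{-R}^Re(\phi_sv_i)\,ds\to0$ for every $R$. Take a limit of their geodesics, and then let $\eta\to0$.

(b) \emph{The fibers of $P$ have at most $N$ points, for some $N$.} A subsequence of the measures $(P_i,dP_i)_*\mu$ converges to a product $\mathfrak m\otimes d\xi$, where $\mathfrak m=\lim(P_i)_*\vol$. By \eqref{eq:ti} this product is invariant under $(z,\xi)\mapsto(z+s\xi,\xi)$. Hence $\mathfrak m$ is translation invariant, and balls of radius $s$ have measure at most $Cs^n$. Small balls of radius $s$ about distinct points of one fiber are disjoint, are mapped into one ball of radius $Cs$, and are limits of balls of volume $\ge c_ns^n$. This bounds their number.

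(c) \emph{$P$ is $1$-Lipschitz.} By (a), each $u_j$ takes all its values on $P^{-1}(0)$. By (b) and connectedness it is constant. So $\ip\xi P$ is a limit of the $1$-Lipschitz functions $B_\xi-B_\xi(x_{t_i})$, for a dense set of $\xi$.

Call a geodesic of $Y$ \emph{straight} if $P$ is isometric on it. The curves in (a) are straight.

(d) \emph{Two straight segments $\alpha,\alpha'$ with the same endpoints coincide.} Fix $s$. Approximate the segments by once broken geodesics in $X$ with common endpoints and with corners near $\alpha(s)$ and $\alpha'(s)$. Join these by Lemma~\ref{lem:pass}, and follow the point at the corresponding fraction of arc length. In the limit we obtain a connected set that contains $\alpha(s)$ and $\alpha'(s)$. It consists of points at parameter $s$ on geodesics with the given endpoints. By (c) it lies in one fiber, so it is a point.

(e) \emph{Through each $y\in Y$ there is exactly one straight line in the direction of the generator $e_j$.} By (b) and (d), at most $N^2$ straight lines lie over $P(y)+\R e_j$. They are permuted by $e_j$, so each is invariant under $qe_j$, where $q=(N^2)!$. Two of them that contain $y$ therefore contain $y+\Z qe_j$, and they coincide by (d).

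(f) By uniqueness, these lines define continuous flows $\psi^j$ on $Y$ that commute with $\Z^m$ and satisfy $P\circ\psi^j_s=P+se_j$ and $\psi_q^j(y)=y+qe_j$. With the limit $\bar\sigma$ of the lines $t\mapsto x_{t_i+t}$, put
\[
 \Sigma(a,t)=\psi^1_{a_1}\circ\dots\circ\psi^m_{a_m}(\bar\sigma(t)).
\]
This is a continuous $q\Z^m$-equivariant section of $P$, and its image is closed. We show that it is onto. Geodesic interpolation on a fine grid approximates $\Sigma$ on $\R^m\times[-R,R]$ by continuous $q\Z^m$-equivariant maps into $X$. These descend to maps from $(\R^m/q\Z^m)\times[-R,R]$ to $X/q\Z^m$ that are isomorphisms on $\pi_1$. The two boundary tori lie near the heights $t_i\pm R$, and each has odd intersection number with the line $t\mapsto x_t$. By \eqref{eq:theta}, a point with $|h-t_i|\le R-C$ can be joined to $x_{t_i}$ without meeting these tori. So the degree over this point is odd, and the point lies in the image. In the limit, $\Sigma$ is onto.

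Hence $P$ is bijective, and by (a) and (c) it is an isometry.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We fix flat limits at heights $t_i^\pm\to\pm\infty$ as in Proposition~\ref{prp:limit}.

\begin{lemma}\label{lem:label}
For almost every $v\in T^1M$ the limit $\xi(v)=\lim_{s\to\infty}\Psi(\gamma_v(s))/s$ exists and lies in $S$, and $B_{\xi(v)}$ calibrates $\gamma_v$.
\end{lemma}

\begin{proof}
If some $B_\xi$ calibrates $\gamma_v$, then $\xi(v)=\xi$ by \eqref{eq:cone} and \eqref{eq:Bcone}. So it suffices to find such a $\xi$.

(a) Consider the geodesics that stay in a fixed compact slab. Here $\xi(v)$ exists almost everywhere by Birkhoff's theorem, and it is a unit vector by \eqref{eq:cone}. The function $1-B_{\xi(v)}(\gamma_v(1))+B_{\xi(v)}(\gamma_v(0))$ is nonnegative and has time average zero. So it vanishes almost everywhere.

(b) Let $h\circ\gamma$ be unbounded. We show that $\gamma$ is calibrated by a $1$-Lipschitz function $B$ with a period $L$, $|L|\le1$. After a reversal of $\gamma$ there are, along a subsequence, times $a_i\to\infty$ with $h(\gamma(a_i))=t_i$, in one of the ends. Translates of $\gamma(a_i+\cdot)$ subconverge to a line with some direction $\xi=(L,\xi_n)$. For $s,s'\in\R$, $k\in\Z^m$ and $T>0$, minimality gives
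\[
 a_i+T-s\le d(\gamma(s),\gamma(s')+k)+(a_i-s')+d(\gamma(a_i)+k,\gamma(a_i+T)).
\]
The last term tends to $|T\xi-k|$. Letting $T\to\infty$ we obtain
\[
 d(\gamma(s),\gamma(s')+k)\ge s'-s+\ip Lk .
\]
So $B(x)=\inf_{s,k}\big(s+\ip Lk+d(\gamma(s)+k,x)\big)$ has the required properties.

(c) Suppose $|L|=1$. The function $B-B_{(L,0)}$ is defined on $M$ and is nondecreasing along $\gamma$. If $\gamma$ is recurrent in both directions, it is constant along $\gamma$, as desired. By the Hopf decomposition of $\phi_1$, it remains to show that a wandering set $E$ of vectors with divergent geodesics and $|L|=1$ is a null set. Let $U_i$ be the set of unit vectors with height within $1$ of $t_i^+$ or $t_i^-$. By Lemma~\ref{lem:linear}(a), the number of $j\in\Z$ with $\phi_jv\in U_i$ tends to infinity for each $v\in E$. Its integral over $E$ is at most $\mu(U_i)\le C$. So $\mu(E)=0$ by Fatou's lemma.

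(d) Suppose $|L|<1$. By Lemma~\ref{lem:linear}(a), whenever $\gamma$ meets a distant level $t_i^\pm$, the function $h\circ\gamma$ is for a long time close to a linear one of slope $\pm\sqrt{1-|L|^2}$. The sign is determined by $B$ and the level. So $\gamma$ cannot pass such a level in both directions. Hence each half of $\gamma$ is bounded in $M$ or converges to an end, and the two halves cannot converge to the same end. Geodesics with one bounded and one divergent half form a null set, by recurrence. So we may assume that $\gamma$ runs from one end to the other, say upwards.

Let $\xi=(L,\sqrt{1-|L|^2})$ and $G_j=b_\xi^j-B$. This function is defined on $M$. It is nonincreasing along $\gamma$ and nondecreasing along the segments calibrated by $b_\xi^j$. Fix $s$, and let $i$ and then $j$ be large. The point $\gamma(s)$ is reached from the level $t_i^-$ both by $\gamma$ and by such a segment. So $G_j(\gamma(s))$ lies between the minimum and the maximum of $G_j$ on this level. By Lemma~\ref{lem:linear} the difference of these two numbers is arbitrarily small. Therefore $G_j(\gamma(s))-G_j(\gamma(s'))\to0$ for all $s,s'$, and $B_\xi$ calibrates $\gamma$.
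\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a unit vector $v$ at $x$ put
\[
 u(v)=B_{\xi(v)}(x)-\ip{\xi(v)}{\Phi(x)}.
\]
This is a locally bounded Borel function, defined almost everywhere on $T^1M$. Since $\xi(v)$ is invariant under the flow, Lemma~\ref{lem:label} shows that the derivative of $u$ along the flow is
\[
 1-\ip{\xi(v)}{d\Phi(v)}=\tfrac12|d\Phi(v)-\xi(v)|^2+\tfrac12\big(1-|d\Phi(v)|^2\big).
\]
Let $\chi$ be a smooth nondecreasing function with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$, and put $\zeta_i^\pm=\chi(h-t_i^\pm)$. Integration by parts along the flow and \eqref{eq:bessel} give
\begin{equation}\label{eq:final}
 \frac12\int(\zeta_i^--\zeta_i^+)\,|d\Phi(v)-\xi(v)|^2\,d\mu\le\int u(v)\,\big(d\zeta_i^+(v)-d\zeta_i^-(v)\big)\,d\mu .
\end{equation}
We show that both terms on the right tend to zero, and omit the signs.

Let $\nu$ be the image of the signed measure $d\zeta_i(v)\,d\mu$ under $v\mapsto\xi(v)$. It does not depend on $i$, because $\xi(v)$ is invariant and $\zeta_i-\zeta_j$ has compact support. So we can compute it in the flat limit. By Lemmas~\ref{lem:linear}(b) and~\ref{lem:label},
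\[
 P_i(\gamma_v(1))-P_i(\gamma_v(0))-\xi(v)\to0
\]
uniformly over $|h-t_i|\le1$. By \eqref{eq:ti} it follows that $dP_i(v)-\xi(v)\to0$ in measure there. Moreover $dP_i$ approaches the isometries in measure, and its last component is $dh$. Hence $\nu$ is a constant multiple of $\xi_n\,d\xi$.

Put $\bar u_i(\xi)=B_\xi(x_{t_i})-\ip\xi{\Phi(x_{t_i})}$. The definition of $\Phi$ says that $\int_S\bar u_i(\xi)\,\xi\,d\xi=0$. In particular $\int\bar u_i\,d\nu=0$, and so
\[
 \int u(v)\,d\zeta_i(v)\,d\mu=\int\big(u(v)-\bar u_i(\xi(v))\big)\,d\zeta_i(v)\,d\mu .
\]
By Lemma~\ref{lem:linear}(b), the oscillation of $B_\xi-\ip\xi\Phi$ on $\{|h-t_i|\le1\}$ tends to zero uniformly in $\xi$. These slabs have bounded volume, so the last integral tends to zero.

Now \eqref{eq:final} shows $d\Phi(v)=\xi(v)$ almost everywhere. Thus $\Phi$ maps almost every geodesic of $X$ isometrically onto a line, and by continuity it does so for every geodesic. Hence $\Phi:X\to\R^n$ preserves distances, and $g$ is flat.
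\end{proof}

\section{Proofs of Theorems \ref{thm:ricci} and \ref{thm:tori}}

In both cases $\bar l(r)=o(r)$, so Sections~2 and~3 apply. We have to verify \eqref{eq:hyp}.

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Here $\rho(r)\le Cr^\lambda$. By \eqref{eq:theta}, the ball $B(p_0,r)$ is covered by $O(r)$ balls of radius $Cr^\lambda$ with centers on $\sigma([-r,r])$. On these $\mathrm{Ric}\ge-Cr^\kappa$. Bishop's volume comparison gives $\log(2+V(r))\le C(r^{\lambda+\kappa/2}+\log r)$. Since $2\lambda+\frac\kappa2<1$, condition \eqref{eq:hyp} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
The images of the coordinate circles show $\bar l(r)=O(r(\log r)^{-1000n-5})$. Let $\Sigma_\pm$ be the given tori through $\sigma(\pm2r)$. They lie at heights $\pm2r+o(r)$, each of them separates the ends, and $\mathcal H^m(\Sigma_\pm)\le Cr^m$. The component of $p_0$ in $M\setminus(\Sigma_+\cup\Sigma_-)$ contains $B(p_0,r)$, and by \eqref{eq:theta} it lies in $M_{[-3r,3r]}$. Proposition~\ref{prp:iso}, applied to its characteristic function, gives $V(r)\le Cr^n$. So \eqref{eq:hyp} holds.
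\end{proof}

\end{document}
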